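# Noncommutative Riesz transforms: weak type (1,1), optimal constants, and Bakry's theorem for quantum Markov semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Junge, Mei and Parcet proved dimension-free $L_p$ estimates for Riesz transforms of Markov semigroups of Fourier multipliers. We prove the weak type $(1,1)$ endpoint and obtain the optimal order $p^2/(p-1)$ of their constants. We also remove the group. The endpoint and half of the $L_p$ inequalities hold for every symmetric quantum Markov semigroup with a carré du champ. The full norm equivalence holds under the sole additional assumption $\Gamma_2\ge0$.

## 1. Introduction

### Setting

Let $M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and write $L_p=L_p(M,\tau)$. Let $T_t=e^{-tA}$ be a weak\*-continuous semigroup of normal, unital, completely positive, $\tau$-symmetric maps. Put $D=\operatorname{dom}A^{1/2}\subset L_2$. Then $D\cap M$ is a $*$-algebra and a core for $A^{1/2}$ [DL].

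A *symmetric bimodule* is a Hilbert space $\mathcal H$ with commuting normal unital left and right actions of $M$, and an antiunitary involution satisfying $(a\xi b)^*=b^*\xi^*a^*$. Throughout, we assume that there is a linear map $\delta:D\to\mathcal H$ into such a bimodule with
$$\|\delta x\|=\|A^{1/2}x\|_2,\qquad \delta(x^*)=(\delta x)^*,\qquad \delta(xy)=x\,\delta y+(\delta x)y,$$
the last identity for $x,y\in D\cap M$. A derivation always exists [CS]. Normality of the actions is the usual requirement that the carré du champ exist.

Inner products are linear in the second variable. Define $|\xi|^2\in L_1$ by $\tau(|\xi|^2a)=\langle\xi,\xi a\rangle$ for $a\in M$. The carré du champ is $\Gamma(x)=|\delta x|^2$. Put $\|\xi\|_{p,c}=\||\xi|\|_p$ and
$$\|\xi\|_{RC_p}=\begin{cases}\max\{\|\xi\|_{p,c},\|\xi^*\|_{p,c}\},&p\ge2,\\ \inf_{\xi=\xi_1+\xi_2}\big(\|\xi_1\|_{p,c}+\|\xi_2^*\|_{p,c}\big),&p<2.\end{cases}$$
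The *Riesz transform* $\mathcal R:L_2\to\mathcal H$ is the partial isometry with $\mathcal RA^{1/2}=\delta$ that vanishes on $\ker A$. Meyer's problem concerns the following inequalities for $x\in D$:
$$(\mathrm R_p)\quad\|\delta x\|_{RC_p}\le K\|A^{1/2}x\|_p,\qquad\qquad(\mathrm{RR}_p)\quad\|A^{1/2}x\|_p\le K\|\delta x\|_{RC_p}.$$
Norms may be infinite, and $0\cdot\infty=0$. The letter $C$ denotes absolute constants.

### Previous results

Theorems A1 and A2 of Junge, Mei and Parcet [JMP] give $(\mathrm R_p)$ and $(\mathrm{RR}_p)$ for $1<p<\infty$ when $M$ is a group von Neumann algebra and $A\lambda(g)=\psi(g)\lambda(g)$. They report constants of order $p^{3/2}$ as $p\to\infty$, with the dual growth as $p\to1$. They leave open whether linear growth holds, even for matrix-valued functions on $\mathbb R^n$ (Remark 1.5 of the 2014 version). Their method comes from Pisier [Pi] and needs special algebraic structure. So do the related results of Lust-Piquard [LP] and of Arhancet and Kriegler [AK].

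For general semigroups, Junge and Mei [JM] proved $(\mathrm{RR}_p)$ for $p\ge2$. They assume $\Gamma_2\ge0$ and a Markov dilation.

More is known in the commutative case.

- Bakry [B] proved Riesz transform estimates under a lower curvature bound. For the Hamming cube, see also [DIPV].
- Ouyang, Spector and Stockdale [OSS] proved a dimension-free weak type $(1,1)$ bound on $\mathbb R^n$. Chen, Jiang, Li and Li [CJLL] extended it to complete manifolds. Further extensions, including Hilbert-valued ones, are in [O, BHV].
- Chen, Duong, Li and Yan [CDLY] proved $(\mathrm R_p)$ for $p>2$ on manifolds satisfying $\Gamma(T_tx)\le C_0T_t\Gamma(x)$.

### New results

The first theorem needs no curvature assumption.

**Theorem A.** *For every $f\in L_2$ there is a decomposition $\mathcal Rf=\xi_1+\xi_2$ in $\mathcal H$ such that*
$$\big\||\xi_1|\big\|_{1,\infty}+\big\||\xi_2^*|\big\|_{1,\infty}\le C\|f\|_1$$
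*and, simultaneously for all $1<p\le2$,*
$$\|\xi_1\|_{p,c}+\|\xi_2^*\|_{p,c}\le\frac C{p-1}\|f\|_p.$$
*Hence $(\mathrm R_p)$ holds with $K=C/(p-1)$ for $1<p\le2$, and $(\mathrm{RR}_p)$ holds with $K=Cp$ for $2\le p<\infty$.*

**Theorem B.** *Suppose that, for some $\kappa\ge0$,*
$$\Gamma(T_tx)\le e^{2\kappa t}\,T_t\Gamma(x)\qquad(x=x^*\in D,\ t\ge0).\tag{BE}$$
*Then for all $x\in D$,*
$$\|\delta x\|_{RC_p}\le Cp^{5/2}\big(\|A^{1/2}x\|_p+\sqrt\kappa\,\|x\|_p\big)\qquad(2\le p<\infty),$$
$$\|A^{1/2}x\|_p\le C(p-1)^{-5/2}\|\delta x\|_{RC_p}+2\sqrt\kappa\,\|x\|_p\qquad(1<p\le2).$$
*In particular, suppose $\Gamma_2\ge0$, meaning that (BE) holds with $\kappa=0$. Then $\|\delta x\|_{RC_p}\simeq\|A^{1/2}x\|_p$ for all $1<p<\infty$, with constants depending only on $p$.*

The semigroups of [JMP] satisfy $\Gamma_2\ge0$, so this contains their main theorem. It also covers, for example, matrix-valued functions on any complete manifold with $\mathrm{Ric}\ge-\kappa$, uniformly in the dimension and the matrix size. There (BE) follows by applying the scalar inequality to the coordinates of $x(\cdot)h$, for each vector $h$. Some hypothesis is needed for $(\mathrm R_p)$ when $p>2$ [CD].

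**Theorem C.** *Let $G$ be a discrete group or a second countable unimodular group, with a continuous conditionally negative length $\psi$. Let $M=M_0\bar\otimes\mathcal L(G)$ with $M_0$ semifinite, and let $A$ be the Fourier multiplier with symbol $\psi$. Then $(\mathrm R_p)$ and $(\mathrm{RR}_p)$ hold for $1<p<\infty$ with*
$$K=C\,\frac{p^2}{p-1}.$$
*Over this class, the order is optimal for both inequalities, as $p\to1$ and as $p\to\infty$. Moreover, in the Gaussian crossed product $N=M_0\bar\otimes(L_\infty(\Omega)\rtimes G)$,*
$$\|\mathcal Rf\|_{L_{1,\infty}(N)}\le2\sqrt2\,\|f\|_1\qquad(f\in L_1\cap L_2).$$

This answers the question of linear growth in [JMP]. To my knowledge, all three theorems are new for noncommutative $M$. I do not claim that the exponent $5/2$ is optimal. Theorem B does not cover the case $C_0>1$ of [CDLY].

### Sources of the methods

The obstacle decomposition in Section 3 adapts the idea of [OSS, CJLL], which goes back to Brézis and Strauss (see [BHV]). The triangular splitting follows Randrianantoanina's treatment of martingales [R]. Lemma 4.3 adapts Stein's Littlewood–Paley argument [St]. Integrating $\Gamma$ by parts against a regularized test function, as in Section 5, also occurs in [St, CDLY].

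Dilating Markov semigroups by free probability is an idea of Junge, Ricard and Shlyakhtenko [JRS]. I have not seen their unpublished manuscript, and Lemma 4.1 proves what is needed here.

## 2. Preliminaries

A normal right module embeds in a direct sum of copies of $L_2$. Thus $\xi\in\mathcal H$ can be viewed as a column over $L_2$ with modulus $|\xi|$. The norms $\|\cdot\|_{p,c}$ therefore satisfy Hölder's inequality and the Riesz–Thorin theorem, and they are lower semicontinuous on $\mathcal H$. In particular,
$$|\langle\xi,\eta\rangle|\le\|\xi\|_{RC_p}\|\eta\|_{RC_{p'}}.$$
Since $\langle g,A^{1/2}x\rangle=\langle\mathcal Rg,\delta x\rangle$, we have
$$\|\mathcal Rg\|_{RC_p}\le K\|g\|_p\ \text{ for all }g\in L_2\quad\Longrightarrow\quad(\mathrm R_p)\text{ and }(\mathrm{RR}_{p'})\text{ with constant }K.\tag{2.1}$$
All our reverse inequalities come from this duality. They therefore remain valid if the infimum defining $RC_p$ is taken over the completed $L_p$-modules. We will also use $\langle\xi,a\xi\rangle=\tau(|\xi^*|^2a)$.

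For self-adjoint $x$, let $\mathsf L_x,\mathsf R_x$ denote its left and right actions on $\mathcal H$. For $F\in C^1(\mathbb R)$, let $\widetilde F(s,t)=\frac{F(s)-F(t)}{s-t}$, extended continuously to the diagonal.

**Lemma 2.1.** *Let $x=x^*\in D$.*

1. *If $F\in C^1(\mathbb R)$ is real, $F'$ is bounded and $F(0)=0$, then $F(x)\in D$ and $\delta F(x)=\widetilde F(\mathsf L_x,\mathsf R_x)\delta x$.*
2. *If $e$ is the kernel projection of $x$, then $e(\delta x)e=0$.*

*Proof.* Part 1 is the chain rule of [CS]. For bounded $x$ and polynomial $F$ it is the Leibniz rule. It extends to $C^1$ functions by uniform approximation of $F'$, because $\delta$ is closed.

For general $x$, take self-adjoint $x_n\in D\cap M$ converging to $x$ in the graph norm. Then $F(x_n)\to F(x)$ in $L_2$, and the resolvents of $x_n$ converge $\sigma$-strongly to those of $x$. The actions are normal and $\widetilde F$ is bounded and continuous, so $\widetilde F(\mathsf L_{x_n},\mathsf R_{x_n})\to\widetilde F(\mathsf L_x,\mathsf R_x)$ strongly. Closedness gives the formula.

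For part 2, take $F_n(s)=n^{-1}\arctan(ns)$. Then $F_n(x)\to0$ in $L_2$, and $\widetilde F_n\to1_{\{(0,0)\}}$ pointwise and boundedly. Hence $\delta F_n(x)\to e(\delta x)e$. By closedness this limit is zero. ∎

## 3. Proof of Theorem A

For $\xi\in\mathcal H$ and $\lambda>0$, put
$$\mathcal N_\lambda(\xi)=\inf\big\{\|e\xi e\|^2+\lambda^2\tau(1-e):e\in M\text{ a projection}\big\}.$$
The function $\mathcal N_\lambda^{1/2}$ is $1$-Lipschitz on $\mathcal H$.

**Proposition 3.1.** *Let $f=f^*\in L_2$ and $\omega(\lambda)=\tau\big(\min(f^2,\lambda|f|)\big)$. Then*
$$\mathcal N_\lambda(\mathcal Rf)\le\min\{2\lambda\|f\|_1,\ 4\omega(\lambda)\}.$$

*Proof.* Fix $\varepsilon>0$ and put $B=A^{1/2}+\varepsilon$. The set
$$\mathcal K=\{g=g^*\in L_2:\|g\|_\infty\le\lambda\}$$
is closed and convex. By subordination it is invariant under $e^{-tB}$. Let $\Psi(g)=\langle f-g,B^{-1}(f-g)\rangle$.

For $\nu>0$, let $g_\nu$ minimize $\Psi(g)+\nu\|g\|_2^2$ on $\mathcal K$, and put $u_\nu=B^{-1}(f-g_\nu)$. Then $\langle u_\nu-\nu g_\nu,k-g_\nu\rangle\le0$ for all $k\in\mathcal K$. Taking $k=e^{-tB}g_\nu$ gives
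$$\langle(1-e^{-tB})u_\nu,g_\nu\rangle\ge\nu\langle g_\nu,(1-e^{-tB})g_\nu\rangle\ge0.$$
Divide by $t$ and let $t\to0$. This gives $\|g_\nu\|_2^2\le\langle f,g_\nu\rangle$, so $(g_\nu)$ is bounded in $L_2$.

Let $g\in\mathcal K$ be a weak limit along a sequence $\nu\to0$. By weak lower semicontinuity, $g$ minimizes $\Psi$ on $\mathcal K$ and $\|g\|_2^2\le\langle f,g\rangle$. With $f_0=f1_{\{|f|\le\lambda\}}$, we have
$$\langle f,g\rangle\le\tfrac12\|f_0\|_2^2+\tfrac12\|g\|_2^2+\lambda\|f-f_0\|_1.$$
We also have $\langle f,g\rangle\le\lambda\|f\|_1$. Thus
$$\|g\|_2^2\le\min\{\lambda\|f\|_1,\ 2\omega(\lambda)\}.\tag{3.1}$$

Put $u=B^{-1}(f-g)\in D$. Minimality gives $\tau(uk)\le\tau(ug)$ for $k\in\mathcal K$. Taking $k=\lambda\operatorname{sgn}(u)1_{\{|u|>1/n\}}$ and letting $n\to\infty$ yields $\lambda\|u\|_1\le\tau(ug)<\infty$. Therefore
$$\tau\big(u_+(\lambda-g)\big)+\tau\big(u_-(\lambda+g)\big)\le0.$$
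Both terms are nonnegative, so $gu_\pm=\pm\lambda u_\pm$. If $e$ is the kernel projection of $u$, it follows that $g^2(1-e)=\lambda^2(1-e)$. Hence $\lambda^2\tau(1-e)\le\|g\|_2^2$.

By Lemma 2.1, $e(\delta B^{-1}f)e=e(\delta B^{-1}g)e$, and this vector has norm at most $\|g\|_2$. So $\mathcal N_\lambda(\delta B^{-1}f)\le2\|g\|_2^2$. Now use (3.1) and let $\varepsilon\to0$, noting that $\delta B^{-1}f\to\mathcal Rf$. ∎

*Proof of Theorem A.* By taking real and imaginary parts, we may assume $f=f^*\ne0$. Put $\xi=\mathcal Rf=\xi^*$ and $\omega_k=\omega(2^k)$ for $k\in\mathbb Z$. Choose projections $e_k'$ with
$$\|e_k'\xi e_k'\|^2+4^k\tau(1-e_k')\le5\omega_k.$$
The projections $e_k=\bigwedge_{j\ge k}e_j'$ increase with $k$, and
$$\|e_k\xi e_k\|^2\le5\omega_k,\qquad\tau(1-e_k)\le5\sum_{j\ge k}4^{-j}\omega_j.\tag{3.2}$$
Since $\omega_k\le\|f\|_2^2$, we have $e_k\uparrow1$. Since $\omega_k\to0$ as $k\to-\infty$, we have $e_k\xi e_k\to0$ in that limit. With $d_k=e_k-e_{k-1}$, telescoping gives
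$$\xi=\xi_1+\xi_2,\qquad\xi_1=\sum_ke_k\xi d_k,\qquad\xi_2=\sum_kd_k\xi e_{k-1}.$$
Both sums are orthogonal. Let $\zeta$ be either $\xi_1$ or $\xi_2^*$. Then $\zeta=\sum_k\zeta d_k$ and $\|\zeta\|\le\|f\|_2$, which settles $p=2$. Also,
$$\sum_{j\le k}\|\zeta d_j\|^2=\|\zeta e_k\|^2\le\|e_k\xi e_k\|^2\le5\omega_k.\tag{3.3}$$

*Weak type.* Since $\omega_k\le2^k\|f\|_1$, (3.2) and (3.3) give
$$\tau\big(1_{\{|\zeta|>2^k\}}\big)\le\tau(1-e_k)+4^{-k}\|\zeta e_k\|^2\le C2^{-k}\|f\|_1.$$

*Strong type.* Let $1<p<2$. Summing two geometric series under the trace gives
$$\Sigma:=\sum_k2^{k(p-2)}\omega_k\le\frac{C\|f\|_p^p}{(p-1)(2-p)}.$$
By (3.2), $\sum_k2^{kp}\tau(d_k)\le C\Sigma$. By (3.3),
$$\sum_k2^{k(p-2)}\|\zeta d_k\|^2=(1-2^{p-2})\sum_k2^{k(p-2)}\|\zeta e_k\|^2\le C(2-p)\Sigma.$$
Operator concavity of $s^{p/2}$ gives $d_k|\zeta|^pd_k\le(d_k|\zeta|^2d_k)^{p/2}$. Applying Hölder's inequality first in $M$ and then in $k$, we obtain
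$$\|\zeta\|_{p,c}^p\le\sum_k\tau(d_k)^{1-p/2}\|\zeta d_k\|^p\le C(2-p)^{p/2}\Sigma\le\frac C{p-1}\|f\|_p^p.$$
The last step uses that $(2-p)^{p/2-1}$ is bounded. This proves the strong type bound, and (2.1) gives the final assertion. ∎

## 4. Estimates for general semigroups

No curvature is assumed in this section. We use three published results.

**(JX)** [JX, Theorems 4.1 and 4.5] For $1<r<\infty$ and $0\le x\in L_r$, there is $y\ge0$ with $\frac1t\int_0^tT_sx\,ds\le y$ for all $t>0$ and $\|y\|_r\le C(r')^2\|x\|_r$.

**(CZ)** [Pa, Theorem A] Let $m\in C^3(\mathbb R\setminus\{0\})$ satisfy $|s^jm^{(j)}(s)|\le1$ for $0\le j\le3$, so that its kernel is a standard Calderón–Zygmund kernel. For every semifinite $N$ and $2\le p<\infty$, the Fourier multiplier $m$ has norm at most $Cp$ on $L_p(\mathbb R;L_p(N))$.

**(Sh)** [Sh] Suppose $\tau$ is finite and $V$ is a normal, unital, completely positive, $\tau$-symmetric map on $M$. Then there is a finite tracial extension $N_0\supset M$ containing an element $s=s^*$ with $E(s)=0$ and $E(sxs)=V(x)$ for $x\in M$. Here $E$ is the trace-preserving conditional expectation onto $M$.

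### Maximal inequalities

Define
$$J_t=(1+tA)^{-1},\qquad\Theta_t=\int_0^\infty\theta(u)T_{tu}\,du,\qquad\theta(u)=(2\pi u)^{-1/2}e^{-u/2}.$$
For $j=1,2$ we have $J_t^j=\int_0^\infty u^{j-1}e^{-u}T_{tu}\,du$. Hence $J_t^jx\le C\Theta_tx$ for $x\ge0$.

Since $\theta$ is a decreasing probability density, $\Theta_t$ is an average of the means in (JX). So each $0\le x\in L_r\cap M$ has a majorant $x^\sharp\in M$ with
$$\Theta_tx\le x^\sharp\quad(t>0),\qquad\|x^\sharp\|_r\le C(r')^2\|x\|_r.\tag{4.1}$$
To obtain a bounded majorant, take $x^\sharp=2cy(c+y)^{-1}$ with $c=\|x\|_\infty$, and use operator monotonicity. By duality, for positive $c_t$ and $1<q<\infty$,
$$\Big\|\int\Theta_t(c_t)\frac{dt}t\Big\|_q\le Cq^2\Big\|\int c_t\frac{dt}t\Big\|_q.\tag{4.2}$$

### A square function estimate

**Lemma 4.1.** *Let $k\in L_1(\mathbb R_+)$ and $2\le p<\infty$. Suppose that $F\mapsto\int_0^\infty k(t)F(\cdot+t)\,dt$ has norm at most $\Lambda$ on $L_p(\mathbb R;L_p(N))$ for every finite tracial $N$. Then $\|\int_0^\infty k(t)T_t\,dt\|_{p\to p}\le\Lambda$.*

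*Proof.* First suppose that $\tau$ is finite and $A=c(1-V)$, with $c>0$ and $V$ as in (Sh). Let $N$ be the free product, amalgamated over $M$, of copies of $N_0$ indexed by $\mathbb Z$. Let $\sigma$ be the shift of the copies. For $\varepsilon>0$, let $U=e^{i\sqrt{c\varepsilon}\,s}$ in copy $0$, and put
$$\alpha=\operatorname{Ad}U\circ\sigma,\qquad\Phi(x)=E(UxU^*)\quad(x\in M).$$
The element $\sigma(\alpha^{n-1}x)$ is generated by the copies with positive index. Freeness and induction therefore give $E\alpha^nx=\Phi^nx$ for $n\ge0$.

Taylor expansion gives $\Phi=1-\varepsilon A+O(\varepsilon^{3/2})$ in the operator norm on $L_p$. Both $\Phi$ and $T_\varepsilon$ are contractions, so $\|\Phi^n-T_{n\varepsilon}\|_{p\to p}=O(n\varepsilon^{3/2})$.

Apply the hypothesis to $F(u)=1_{[0,L]}(u)\,\alpha^{\lfloor u/\varepsilon\rfloor}x$, whose norm is $L^{1/p}\|x\|_p$. For $0\le u\le L-\sqrt L$,
$$E\alpha^{-\lfloor u/\varepsilon\rfloor}\int_0^\infty k(t)F(u+t)\,dt=\int_0^{L-u}k(t)\,\Phi^{\lfloor(u+t)/\varepsilon\rfloor-\lfloor u/\varepsilon\rfloor}x\,dt.$$
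As $\varepsilon\to0$ and $L\to\infty$, the right side tends to $\int k(t)T_tx\,dt$ in $L_p$, uniformly in these $u$. Since $E\alpha^{-n}$ is a contraction, the claim follows in this case.

In general, fix $h>0$. For a projection $e$ of finite trace, define on $eMe$
$$V_e(x)=eT_h(x)e+d_exd_e,\qquad d_e=\big(eT_h(1-e)e\big)^{1/2}.$$
This map is normal, unital, completely positive and symmetric. As $e\uparrow1$, $d_e\to0$ strongly, so the contractions $x\mapsto V_e(exe)$ converge strongly to $T_h$ on $L_2$. Consequently
$$T_tx=\lim_{h\to0}\lim_{e\uparrow1}\exp\big(-t(1-V_e)/h\big)(exe)$$
in $L_2$, locally uniformly in $t$. The first case and lower semicontinuity of the $L_p$ norm finish the proof. ∎

**Lemma 4.2.** *If $2\le p<\infty$ and $f\in L_2\cap L_p$ is orthogonal to $\ker A$, then*
$$\Big\|\int_0^\infty\big|(tA)^{1/2}J_t^2f\big|^2\frac{dt}t\Big\|_{p/2}\le Cp^2\|f\|_p^2.$$

*Proof.* Fix $s\in\mathbb R$ and put $m_n(z)=(z+1/n)^{is}(1+z/n)^{-2}$. This function is holomorphic for $\operatorname{Re}z>-1/n$ and decays quadratically. It is therefore the Laplace transform of a function in $L_1(\mathbb R_+)$.

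On the sector $|\arg z|<3\pi/4$ we have $|m_n|\le2e^{3\pi|s|/4}$. By Cauchy's estimates, its restriction to $i\mathbb R$ satisfies the bounds in (CZ) up to the factor $Ce^{3\pi|s|/4}$. Apply Lemma 4.1 and let $n\to\infty$ to obtain
$$\|A^{is}f\|_p\le Cp\,e^{3\pi|s|/4}\|f\|_p.$$

Next,
$$\int_0^\infty\frac{z^{1/2-is}}{(1+z)^2}\frac{dz}z=\frac{\pi(\frac12+is)}{\cosh\pi s}.$$
Apply Plancherel's theorem for the Mellin transform to $t\mapsto\big((tA)^{1/2}J_t^2f\big)a$, for each $a\in M$. This gives the identity in $L_1$
$$\int_0^\infty\big|(tA)^{1/2}J_t^2f\big|^2\frac{dt}t=\frac\pi2\int_{\mathbb R}\frac{\frac14+s^2}{\cosh^2\pi s}\,|A^{is}f|^2\,ds.$$
The triangle inequality in $L_{p/2}$ concludes the proof. ∎

### Two weighted estimates

Fix $2<q<\infty$ and put $r=q'$ and $1/\beta=1-2/q=(2-r)/r$. Fix $0\le\phi\in L_1\cap M$ with $\|\phi\|_r\le1$, and define
$$\rho=(\phi^\sharp)^{2-r},\qquad W(\xi)=\langle\xi,\rho\xi+\xi\rho\rangle.$$
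By (4.1), $\|\rho\|_\beta\le Cq^2$.

**Lemma 4.3.** *For $j=1,2$ and $(\xi_t)\in L_2(\mathbb R_+,\frac{dt}t;\mathcal H)$,*
$$\int_0^\infty\big|\langle\xi_t,\sqrt t\,\delta J_t^j\phi\rangle\big|\frac{dt}t\le C\sqrt q\,\Big(\int_0^\infty W(\xi_t)\frac{dt}t\Big)^{1/2}.$$

*Proof.* For $\varepsilon>0$ and $a\ge0$, let $F(a)=(a+\varepsilon)^{r-1}-\varepsilon^{r-1}$ and $F_1(a)=\int_0^aF$. Then $0\le F_1(a)\le a^r$. Put $\phi_s=T_s\phi$ and
$$I(s)=\langle\delta F(\phi_s),\delta\phi_s\rangle=-\frac d{ds}\tau\big(F_1(\phi_s)\big).$$
Thus $\int_0^\infty I\le1$. For $a,b\ge0$,
$$\widetilde F(a,b)\ge\frac{r-1}{a^{2-r}+b^{2-r}+\varepsilon^{2-r}}.$$
Since $1/(r-1)\le q$, the chain rule and Cauchy–Schwarz give
$$|\langle\xi,\delta\phi_s\rangle|^2\le q\,I(s)\,\big\langle\xi,\ \phi_s^{2-r}\xi+\xi\phi_s^{2-r}+\varepsilon^{2-r}\xi\big\rangle.$$
Operator concavity and monotonicity give $\int\theta(u)\phi_{tu}^{2-r}du\le(\Theta_t\phi)^{2-r}\le\rho$. Also $u^{j-1}e^{-u}\le C\sqrt u\,\theta(u)$. Cauchy–Schwarz in $u$ therefore yields
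$$|\langle\xi,\delta J_t^j\phi\rangle|^2\le Cq\,\Big(\int_0^\infty uI(tu)\theta(u)\,du\Big)\big(W(\xi)+\varepsilon^{2-r}\|\xi\|^2\big).$$
The first bracket has $dt$-integral at most $1$. Apply Cauchy–Schwarz in $t$ and let $\varepsilon\to0$. ∎

**Lemma 4.4.** *If $\xi=\xi^*$ belongs to any symmetric bimodule and $a\in M_+$, then*
$$\langle\xi,a\xi\rho\rangle=\langle\xi,\rho\xi a\rangle\le\|\rho\|_\beta\,\|a\|_q\,\big\||\xi|^2\big\|_q.$$

*Proof.* The equality follows by applying the involution. By homogeneity, assume $\|a\|_q=\|\rho\|_\beta=1$. Since $1/q+1/\beta=1/r$, Young's inequality for the commuting operators $\mathsf L_a,\mathsf R_\rho$ gives
$$\langle\xi,a\xi\rho\rangle\le\frac rq\,\tau\big(|\xi|^2a^{q/r}\big)+\frac r\beta\,\tau\big(|\xi|^2\rho^{\beta/r}\big)\le\big\||\xi|^2\big\|_q.\qquad∎$$

## 5. Proof of Theorem B

Assume (BE) with $\kappa>0$. The case $\kappa=0$ is treated at the end. We derive a quadratic inequality for $\|\delta v\|_{p,c}$ in which the curvature term can be discarded because of its sign.

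### Step 1. Two consequences of curvature

Let $u=u^*\in\operatorname{dom}A^2$, and let $0\le\chi\in M\cap\operatorname{dom}A$ with $A\chi\in M$. By (BE),
$$\tau\big(\chi\,\Gamma(T_su)\big)\le e^{2\kappa s}\tau\big(T_s(\chi)\Gamma(u)\big),$$
with equality at $s=0$. Differentiating there gives
$$\tau\big((A\chi)\Gamma(u)\big)\le2\operatorname{Re}\langle\delta u,(\delta Au)\chi\rangle+2\kappa\,\tau\big(\chi\Gamma(u)\big).\tag{5.1}$$

Next let $x=x^*\in L_2\cap M$ and $0\le a\in L_1\cap M$. For $0<s<t$, the Leibniz rule and (BE) give
$$\frac d{ds}\tau\big(T_s(a)(T_{t-s}x)^2\big)=2\tau\big(T_s(a)\Gamma(T_{t-s}x)\big)\ge2e^{-2\kappa s}\tau\big(a\,\Gamma(T_tx)\big).$$
Integration yields the usual reverse Poincaré inequality $\Gamma(T_tx)\le(\frac1{2t}+\kappa)T_t(x^2)$. By convexity of $\xi\mapsto|\xi|^2$,
$$\Gamma(J_tx)\le\int_0^\infty\frac{e^{-2u}}{\theta(u)}\Gamma(T_{tu}x)\,du=2\pi\int_0^\infty ue^{-u}\,\Gamma(T_{tu}x)\,\theta(u)\,du.$$
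Hence
$$t\,\Gamma(J_tx)\le C\,\Theta_t(x^2)\qquad(0<t\le1/\kappa).\tag{5.2}$$

### Step 2. Notation

Let $p>4$, $q=p/2$ and $t_0=1/(8\kappa)$. Take $v=J_\varepsilon v_0$, where $v_0=v_0^*\in L_2\cap M$ and $0<\varepsilon\le t_0$. Then $v,Av\in L_2\cap M$. By (5.2), $\Gamma(v)\in L_1\cap M$, so
$$X:=\|\Gamma(v)\|_q^{1/2}<\infty.$$
For $0<t\le t_0$, define the self-adjoint elements
$$v_t=J_tv,\qquad w_t=v-v_t=tAv_t,\qquad x_t=t^{-1/2}w_t,\qquad y_t=J_tx_t,\qquad\eta_t=\sqrt t\,\delta y_t.$$
The $L_2$ and $L_\infty$ norms of $x_t$ and $y_t$ are $O(\sqrt t)$, and so is $\|\eta_t\|$. In Steps 2 to 4, integrals in $t$ run over $(0,t_0)$. Put
$$S=\int y_t^2\frac{dt}t\in M,\qquad Y=\|S\|_q^{1/2}.$$
Since $y_t=(tA)^{1/2}J_t^2A^{1/2}v$, Lemma 4.2 gives
$$Y\le Cp\,\|A^{1/2}v\|_p.\tag{5.3}$$
We have $w_t=\int_0^ts^{-1/2}y_s\,ds$. The Cauchy–Schwarz and Hardy inequalities, applied to $w_th$ for vectors $h$, give
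$$x_t^2\le S,\qquad\int x_t^2\frac{dt}t\le4S.\tag{5.4}$$
By (5.2), $|\eta_t|^2\le C\Theta_t(x_t^2)$. Combining this with (5.4), (4.1) in $L_q$, and (4.2), we get
$$|\eta_t|^2\le CS^\sharp,\qquad\|S^\sharp\|_q\le CY^2,\qquad\Big\|\int|\eta_t|^2\frac{dt}t\Big\|_q\le Cq^2Y^2.\tag{5.5}$$

### Step 3. The differential inequality

Let $\phi,\rho,W$ be as in Section 4, and put $Z(t)=\tau\big((J_t\phi)\,\Gamma(v_t)\big)$. This function is $C^1$ for $t>0$, and $Z(0+)=\tau(\phi\Gamma(v))$.

We have $\partial_tJ_t=-AJ_t^2$ and $\partial_tv_t=-t^{-1}J_tw_t$. Applying (5.1) with $u=v_t$ and $\chi=J_t^2\phi$ gives
$$-tZ'(t)\le2\kappa t\,\tau\big((J_t^2\phi)\Gamma(v_t)\big)+2\operatorname{Re}\langle\delta v_t,(\delta w_t)J_t^2\phi\rangle+2\operatorname{Re}\langle\delta v_t,(\delta J_tw_t)J_t\phi\rangle.\tag{5.6}$$
For self-adjoint $z,\chi\in D\cap M$, write $(\delta z)\chi=\delta(z\chi)-z\,\delta\chi$. Since $v_t=v-w_t$ and $Av_t=w_t/t$,
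$$\langle\delta v_t,(\delta z)\chi\rangle=t^{-1}\tau(w_tz\chi)-\langle z\,\delta v,\delta\chi\rangle+\langle z\,\delta w_t,\delta\chi\rangle.$$
We use this identity twice.

First take $z=w_t$ and $\chi=J_t^2\phi$. Then
$$2\operatorname{Re}\langle w_t\delta w_t,\delta\chi\rangle=\langle\delta(w_t^2),\delta\chi\rangle=\tau(w_t^2A\chi),$$
and $tA\chi=J_t\phi-J_t^2\phi$. Thus
$$2\operatorname{Re}\langle\delta v_t,(\delta w_t)J_t^2\phi\rangle=\tau\big(x_t^2(J_t\phi+J_t^2\phi)\big)-2\operatorname{Re}\langle x_t\delta v,\sqrt t\,\delta J_t^2\phi\rangle.\tag{5.7}$$

Next take $z=J_tw_t=\sqrt t\,y_t$ and $\chi=J_t\phi$. Using $z\,\delta w_t=\delta(zw_t)-(\delta z)w_t$ and $\chi+tA\chi=\phi$, we obtain
$$\langle\delta v_t,(\delta J_tw_t)J_t\phi\rangle=\tau(x_ty_t\phi)-\langle y_t\delta v+\eta_tx_t,\sqrt t\,\delta J_t\phi\rangle.\tag{5.8}$$

The right sides of (5.7) and (5.8) contain the fixed vector $\delta v$ in place of $\delta v_t$. This is what allows us to control weights acting on both sides.

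### Step 4. Estimating the terms

Integrate (5.6) against $dt/t$ and insert (5.7) and (5.8).

*The boundary term and the $\kappa$ term.* By (5.2), $Z(t_0)\le C\kappa\|v\|_p^2$. By (BE),
$$\|\delta v_t\|_{p,c}\le X\int_0^\infty e^{-u+\kappa tu}\,du\le\tfrac87X.$$
So the first term on the right of (5.6) contributes at most $2\kappa t_0(8/7)^2X^2\le X^2/2$.

*The terms without $\delta$.* We have $J_t^j\phi\le C\phi^\sharp$ and $x_ty_t+y_tx_t\le x_t^2+y_t^2$. By (5.4) and (4.1), these terms contribute at most $Cq^2Y^2$.

*The remaining terms.* By Lemma 4.3, it suffices to bound the integrals of $W(x_t\delta v)$, $W(y_t\delta v)$ and $W(\eta_tx_t)$. We apply Lemma 4.4 in the symmetric bimodules $\mathcal H$, $L_2(\frac{dt}t;L_2)$ and $L_2(\frac{dt}t;\mathcal H)$.

If $z_t$ is $x_t$ or $y_t$, then
$$\int W(z_t\delta v)\frac{dt}t=\int\big\langle z_t,\rho\,z_t\Gamma(v)\big\rangle_{L_2}\frac{dt}t+\Big\langle\delta v,\Big(\int z_t^2\frac{dt}t\Big)(\delta v)\rho\Big\rangle.$$
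By Lemma 4.4 and (5.4), each summand is at most $4\|\rho\|_\beta X^2Y^2$.

By (5.4) and (5.5),
$$W(\eta_tx_t)=\langle\eta_t,\rho\,\eta_tx_t^2\rangle+\tau\big(x_t|\eta_t|^2x_t\rho\big)\le\langle\eta_t,\rho\,\eta_tS\rangle+C\langle x_t,S^\sharp x_t\rho\rangle_{L_2}.$$
Lemma 4.4 and (5.5) now give
$$\int W(\eta_tx_t)\frac{dt}t\le Cq^2\|\rho\|_\beta Y^4.$$
Since $\|\rho\|_\beta\le Cq^2$, the remaining terms contribute at most $Cq^{3/2}(XY+qY^2)$.

Collecting the estimates and taking the supremum over $\phi$ gives
$$X^2\le\tfrac12X^2+C\kappa\|v\|_p^2+Cq^{3/2}XY+Cq^{5/2}Y^2.$$
Since $X$ is finite, $X\le Cq^{3/2}Y+C\sqrt\kappa\|v\|_p$. By (5.3),
$$\|\delta v\|_{p,c}\le Cp^{5/2}\|A^{1/2}v\|_p+C\sqrt\kappa\,\|v\|_p.\tag{5.9}$$

### Step 5. Conclusion

Let $Q=(A^{1/2}+\sqrt\kappa)^{-1}$. By subordination, $\|\sqrt\kappa\,Q\|\le1$ and $\|A^{1/2}Q\|\le2$ on every $L_p$, including $L_\infty$. For $g=g^*\in L_2\cap M$, apply (5.9) to $v=J_\varepsilon Qg$ and let $\varepsilon\to0$. Lower semicontinuity gives
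$$\|\delta Qg\|_{p,c}\le Cp^{5/2}\|g\|_p.$$
By linearity and density this extends to all $g\in L_2\cap L_p$. Since $\delta Q:L_2\to\mathcal H$ is a contraction, interpolation between the exponents $2$ and $5$ covers $2\le p\le4$. Finally, $(\delta Qg)^*=\delta Q(g^*)$. Thus
$$\|\delta Qg\|_{RC_p}\le Cp^{5/2}\|g\|_p\qquad(2\le p<\infty).\tag{5.10}$$

Taking $g=A^{1/2}x+\sqrt\kappa\,x$ proves the first inequality of Theorem B. The second follows from (5.10) at the exponent $p'$ and the identity
$$\langle g,A^{1/2}x\rangle=\langle\delta Qg,\delta x\rangle+\sqrt\kappa\,\langle A^{1/2}Qg,x\rangle.$$

If (BE) holds with $\kappa=0$, it holds for every $\kappa>0$. As $\kappa\to0$, $\delta Qg\to\mathcal Rg$ in $\mathcal H$. So (5.10) holds with $\mathcal R$ in place of $\delta Q$, and (2.1) applies. Together with Theorem A, this gives the norm equivalence. ∎

## 6. Proof of Theorem C

Write $\psi(g)=\|b(g)\|^2$ for a cocycle $b$ with values in a real Hilbert space. Let $h\mapsto\gamma(h)$ be the standard Gaussian process on $\Omega$ indexed by that space. The cocycle law shows that
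$$\beta_t\big(F\lambda(g)\big)=Fe^{it\gamma(b(g))}\lambda(g),\qquad F\in M_0\bar\otimes L_\infty(\Omega),$$
defines a group of trace-preserving automorphisms of $N$. Its generator on $L_2(N)$ multiplies the $g$-th Fourier coefficient by $i\gamma(b(g))$.

Let $\delta$ be the restriction of this generator to $D$. Up to the factor $i$, it is the derivation of [JMP]. It takes values in the symmetric bimodule $\mathcal H\subset L_2(N)$ of elements whose coefficients lie in the first Gaussian chaos. For $\zeta\in L_2(N)$, the modulus defined in Section 1 is $E(\zeta^*\zeta)^{1/2}$, where $E:N\to M$ is the conditional expectation. So our norms are those of [JMP, Theorem A2].

**The $L_p$ bounds.** Theorem A gives the required bound for $\mathcal R$ when $p\le2$. For $p\ge2$ it is enough to rearrange the argument of [Pi, JMP], as follows.

Let $H$ multiply the $g$-th coefficient by $i\operatorname{sgn}\gamma(b(g))$. This is the Hilbert transform along $(\beta_t)$. Apply (CZ) and Coifman–Weiss transference [CW] to the Schwartz symbols $s(s^2+n^{-2})^{-1/2}e^{-s^2/n}$, and let $n\to\infty$. This gives $\|H\|_{L_p(N)\to L_p(N)}\le Cp$.

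Let $P$ be the orthogonal projection of $L_2(N)$ onto $\mathcal H$. For $h\ne0$, the first-chaos component of $\operatorname{sgn}\gamma(h)$ is $\sqrt{2/\pi}\,\gamma(h)/\|h\|$. Hence $\mathcal Rf=\sqrt{\pi/2}\,PHf$. Since $P$ commutes with the right action of $M$,
$$E\big((\mathcal Rf)^*\mathcal Rf\big)\le\tfrac\pi2\,E\big((Hf)^*Hf\big).$$
As $E$ is contractive on $L_{p/2}$, we get $\|\mathcal Rf\|_{p,c}\le Cp\|f\|_p$. The same holds for $(\mathcal Rf)^*=\mathcal R(f^*)$. Now (2.1) gives $(\mathrm R_p)$ and $(\mathrm{RR}_p)$ for all $1<p<\infty$ with $K=Cp^2/(p-1)$.

**Optimality.** Take $G=\mathbb Z$, $\psi(k)=k^2$ and $M_0=\mathbb C$. Then $\mathcal H\cong L_2(\mathbb T)$, the $RC_p$ norm is the $L_p$ norm, and $\mathcal R$ is the conjugate function operator up to sign. Its $L_p$ norm is classically of order $p^2/(p-1)$. Since $\mathcal R^2=-1$ on functions of mean zero, neither inequality admits a smaller order.

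**Weak type.** Let $f=f^*$ and $\xi=\mathcal Rf\in L_2(N)$. For a projection $e\in M$, the operator
$$\xi-e\xi e=(1-e)\xi+e\xi(1-e)$$
has support of trace at most $2\tau(1-e)$. Hence, for $s>0$,
$$\tau_N\big(1_{\{\xi^*\xi>s^2\}}\big)\le\inf_e\big\{2\tau(1-e)+s^{-2}\|e\xi e\|^2\big\}=s^{-2}\mathcal N_{\sqrt2s}(\xi)\le\frac{2\sqrt2}s\|f\|_1,$$
by Proposition 3.1. For general $f$, apply this in $M_2(M)$ to $\begin{pmatrix}0&f\\f^*&0\end{pmatrix}$, which doubles both sides. ∎
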